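\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\OCA}{\mathrm{OCA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Fell}{Fell}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

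\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definitioni}[theoremi]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Approximate automorphisms and Ulam stability]{Approximate automorphisms and Ulam stability of separable $\Cstar$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every separable $\Cstar$-algebra which is not of type I has approximate automorphisms that are far from all linear maps. Thus Ulam stability and the strong Kadison--Kastler conjecture fail for each such algebra, including the CAR algebra. We also determine which classes of separable $\Cstar$-algebras closed under ideals and quotients are Ulam stable, answering a question of McKenney and Vignati for these classes, and we give applications to corona rigidity.
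\end{abstract}
\maketitle

\section{Introduction}

Kadison and Kastler (\cite{KK}) measured the distance $d(A,B)$ between two operator algebras on a Hilbert space by the Hausdorff distance between their unit balls. In its strong form, their conjecture predicts that close algebras are conjugate by a unitary close to $1$. This holds for injective von Neumann algebras (see \cite{Chr}), and a proof for all von Neumann algebras appears in the recent preprint \cite{OAI}. Close separable nuclear $\Cstar$-algebras are always conjugate (\cite{CSSWW}), but Johnson (\cite{Jo82}) found close copies of $C([0,1],\cK)$ for which the unitary cannot be taken close to $1$.

The abstract counterpart of this problem is Ulam stability. It concerns \emph{$\e$-isomorphisms}: maps, not assumed to be linear, which satisfy the axioms of an isomorphism on the unit ball up to an error $\e$ (see \S\ref{subsec:maps}). Distances between maps are always uniform distances on the unit ball.

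\begin{definitioni}
Let $\cC$ be a class of $\Cstar$-algebras closed under isomorphism.
\begin{enumerate}
\item $\cC$ is \emph{Ulam stable} if for each $\e>0$ there is $\delta>0$ such that every $\delta$-isomorphism between members of $\cC$ is within $\e$ of an isomorphism.
\item $\cC$ is \emph{strongly Kadison--Kastler stable} if for each $\e>0$ there is $\delta>0$ such that any $A,B\subseteq\cB(H)$ in $\cC$ with $d(A,B)<\delta$ are conjugate by a unitary $u$ with $\norm{u-1}<\e$.
\end{enumerate}
A single algebra has one of these properties if its isomorphism class does.
\end{definitioni}

Ulam stability is the step in the rigidity theory of reduced products that set theory leaves open. McKenney and Vignati (\cite[Theorem~6.1]{MV}) proved from $\OCA+\MA_{\aleph_1}$ that, under mild hypotheses, isomorphisms $\prod A_n/\bigoplus A_n\to\prod B_n/\bigoplus B_n$ are induced by sequences of $\e_n$-isomorphisms with $\e_n\to0$; see also \cite{Vi}. These can always be replaced by true isomorphisms exactly when the class from which the algebras are drawn is Ulam stable (\cite[Theorem~3.16]{MV}). They therefore asked for a determination of the Ulam stable classes (\cite[Question~10.1]{MV}), and they singled out UHF algebras and subhomogeneous algebras as test cases.

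The finite-dimensional algebras (\cite{Fa}) and the abelian algebras (\cite{Se}) form Ulam stable classes. Alekseev, Farah and Thom (\cite{AFT}) observed that $C([0,1],\cK)$ is not Ulam stable, by Johnson's example. Much more is known if the correcting homomorphism may take values in a von Neumann algebra. After \cite{MV2,AFT}, Roydor (\cite{Ro}) proved that this weaker form of stability is equivalent to nuclearity, and the heart of his positive result is the approximation of approximate homomorphisms by linear maps. Our first theorem says that this approximation is impossible if one has to stay inside the algebra.

\begin{theoremi}\label{thmi:main}
Let $A$ be a separable $\Cstar$-algebra which is not of type I, and let $\e>0$.
\begin{enumerate}
\item There is an $\e$-automorphism $\varphi$ of $A$ such that $\norm{\varphi-T}\geq1-\e$ for every linear map $T\colon A\to A$.
\item There are copies $A_1,A_2$ of $A$ on a separable Hilbert space with $d(A_1,A_2)<\e$, such that $\norm{T-\id_{A_1}}\geq1-\e$ for every linear map $T\colon A_1\to A_2$.
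\end{enumerate}
In particular, $A$ is neither Ulam stable nor strongly Kadison--Kastler stable.
\end{theoremi}

The constant $1$ is optimal, as $T=0$ shows. The theorem applies to the CAR algebra, the Cuntz algebras and the Jiang--Su algebra. As far as we know, both stability questions were open for each of them. The proof also covers some type I algebras (Theorem~\ref{thm:instability}), and this leads to a classification.

\begin{definitioni}
A \emph{block} is a $\Cstar$-algebra which is either homogeneous of finite degree or elementary, that is, isomorphic to some $\cK(H)$. The \emph{height} $\hgt(A)$ is the least $n$ for which there are ideals $0=I_0\subseteq\dots\subseteq I_n=A$ such that each $I_{k+1}/I_k$ is a $c_0$-direct sum of blocks. If there is no such $n$, the height is infinite.
\end{definitioni}

\begin{theoremi}\label{thmi:classes}
Let $\cC$ be a class of separable $\Cstar$-algebras which is closed under isomorphism, ideals and quotients. The following are equivalent.
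\begin{enumerate}
\item $\cC$ is Ulam stable.
\item $\cC$ is strongly Kadison--Kastler stable.
\item $\sup_{A\in\cC}\hgt(A)<\infty$.
\end{enumerate}
\end{theoremi}

\begin{corollaryi}\label{cori:examples}
The following hold, and remain true with strong Kadison--Kastler stability in place of Ulam stability.
\begin{enumerate}
\item A simple separable $\Cstar$-algebra is Ulam stable if and only if it is elementary.
\item Let $A$ be separable, and suppose that $A\cong A\otimes\cK$ or that $A$ has continuous trace. Then $A$ is Ulam stable if and only if $\hgt(A)<\infty$.
\item The full or reduced $\Cstar$-algebra of a countable group is Ulam stable if and only if the group is virtually abelian.
\item For each $n$, the class of separable $n$-subhomogeneous algebras is Ulam stable. The class of all unital separable subhomogeneous algebras is not.
\end{enumerate}
\end{corollaryi}

For reduced products we obtain the following. The terminology is that of \cite{MV}, and is recalled in \S\ref{sec:redprod}.

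\begin{theoremi}\label{thmi:corona}
Let $A_n$ and $B_n$, for $n\in\NN$, be unital separable $\Cstar$-algebras.
\begin{enumerate}
\item If infinitely many $A_n$ are not of type I then, in $\ZFC$, $\prod A_n/\bigoplus A_n$ has a topologically trivial automorphism with no bounded linear lift.
\item Assume $\OCA+\MA_{\aleph_1}$. If the $A_n$ and $B_n$ have no nontrivial central projections and $\sup_n\hgt(A_n)<\infty$, then every isomorphism $\prod A_n/\bigoplus A_n\to\prod B_n/\bigoplus B_n$ is algebraically trivial.
\end{enumerate}
\end{theoremi}

A first example of an automorphism of a reduced power that is not algebraically trivial was obtained in \cite{AFT} from Johnson's algebra. Theorem~\ref{thmi:corona} shows that every infinite-dimensional simple unital separable algebra gives one.

Let us describe where the proofs come from. For Theorem~\ref{thmi:main} we build inner automorphisms whose oscillation on each fixed element is eventually small, but which keep making small changes to the coordinates treated earlier. A linear map has to ignore these changes, and a biased random walk shows that its errors accumulate. Obstructions of this kind to weak$^*$-continuous selection over trees are familiar from the theory of twisted sums of Banach spaces (\cite{CCKY}). Our supply of central sequences draws on ideas from \cite{AP,Arc,Arv,KOS}. The prototype for the second obstruction, in \S\ref{sec:classes}, is Johnson's example. The positive half of Theorem~\ref{thmi:classes} combines Roydor's theorem with classical perturbation methods, and has many antecedents: see \cite{Ph} for ideals of close algebras, \cite{PR} for continuous trace algebras, \cite{Kh} for extensions, and \cite{Jo94} for subhomogeneous algebras. We do not obtain a criterion for every individual type I algebra; the remaining case is described in Question~\ref{q:single}.

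In \S\ref{sec:prel} we collect background, and in \S\ref{sec:apmaps} we explain how our approximate maps arise. Theorem~\ref{thmi:main} is reduced to two lemmas in \S\ref{sec:statements}, and these are proved in \S\ref{sec:proofs}. Algebras of finite height are treated in \S\ref{sec:stability}. The other results stated above are derived in \S\ref{sec:classes} and \S\ref{sec:redprod}, and \S\ref{sec:questions} contains questions.

\section{Preliminaries}\label{sec:prel}

We refer to \cite{Bl} for the general theory. Homomorphisms preserve adjoints and ideals are closed and two-sided. We write $\tilde A$ for the minimal unitization of $A$ and $\cM(A)$ for its multiplier algebra. We regard $A$ as the algebra of constant sequences in $A_\infty=\ell_\infty(A)/c_0(A)$.

\subsection{Approximate isomorphisms}\label{subsec:maps}
For any map $\varphi$ between normed spaces let $\norm{\varphi}=\sup_{\norm{a}\le1}\norm{\varphi(a)}$. Following \cite[\S3]{MV}, a map $\varphi\colon A\to B$ with $\norm{\varphi}\le1$ is an \emph{$\e$-homomorphism} if the suprema of
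\[
\norm{\varphi(\lambda a+\mu b)-\lambda\varphi(a)-\mu\varphi(b)},\quad
\norm{\varphi(a^*)-\varphi(a)^*},\quad
\norm{\varphi(ab)-\varphi(a)\varphi(b)},
\]
over contractions $a,b$ and scalars $|\lambda|,|\mu|\le1$, are less than $\e$. It is an \emph{$\e$-isomorphism} if in addition $\sup_{\norm{a}\le1}\bigl|\norm{\varphi(a)}-\norm{a}\bigr|<\e$, and each contraction in $B$ is at distance less than $\e$ from the image of a contraction. If $A=B$ we call it an \emph{$\e$-automorphism}.

\subsection{Two composition series}
Let $\Bl(A)$ be the closed sum of all ideals of $A$ which are blocks. For each $d$, the closed sum of the $d$-homogeneous ideals is $d$-homogeneous. These sums and the infinite-dimensional elementary ideals are pairwise orthogonal, so $\Bl(A)$ is a $c_0$-direct sum of blocks. Define
\[
\Bl_0(A)=0,\qquad \Bl_{k+1}(A)/\Bl_k(A)=\Bl(A/\Bl_k(A)).
\]
A quotient of a direct sum of blocks is again one. By induction, every ideal of height at most $k$ is therefore contained in $\Bl_k(A)$. Hence $\hgt(A)$ is the least $k$ with $\Bl_k(A)=A$, and a closed sum of ideals of height at most $k$ has height at most $k$. Clearly $\hgt(A)\le\hgt(I)+\hgt(A/I)$. Algebras of finite height are of type I, hence nuclear. An $n$-subhomogeneous algebra has height at most $n$.

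A positive element is \emph{abelian} if it has rank at most one in every irreducible representation. Let $\Fell(A)$ be the ideal generated by the abelian elements, and define
\[
\Fell_0(A)=0,\qquad \Fell_{k+1}(A)/\Fell_k(A)=\Fell(A/\Fell_k(A)).
\]
The \emph{Fell height} of $A$ is the least $k$ with $\Fell_k(A)=A$, or $\infty$ if there is none. Since $\Fell(A)$ is liminal, an algebra which is not of type I has infinite Fell height.

\subsection{Perturbation theorems}
The results of this subsection are needed only in \S\ref{sec:stability}.

\begin{theorem}[{\cite[Theorem~A and \S2.2]{Ro}}]\label{thm:roydor}
For every $\e>0$ there is $\delta>0$ such that every $\delta$-homomorphism from any nuclear $\Cstar$-algebra into any von Neumann algebra is within $\e$ of a homomorphism.\qed
\end{theorem}

\begin{theorem}[{\cite[\S4]{Chr}}]\label{thm:christensen}
There is a constant $C$ with the following property. If $M,N\subseteq\cB(H)$ are weakly closed $^*$-algebras, $M$ is injective and $d(M,N)<\gamma<1/C$, then $uNu^*=M$ for a unitary $u$ with $\norm{u-1}\le C\gamma$.\qed
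\end{theorem}

The units of $M$ and $N$ need not agree, since they are close and can first be matched by a unitary near $1$. Recall also that passing to weak closures does not increase $d$ (\cite{KK}). The next lemma is a standard use of amenability.

\begin{lemma}\label{lem:intertwine}
Let $D$ be separable and nuclear, and let $Q$ be $\cB(H)$ or the corona of a separable $\Cstar$-algebra. If $\tau_1,\tau_2\colon D\to Q$ are homomorphisms and $\norm{\tau_1-\tau_2}\le\gamma<1/2$, then $\tau_2=\Ad w\circ\tau_1$ for a unitary $w\in Q$ with $\norm{w-1}\le4\gamma$.
\end{lemma}

\begin{proof}
Adjoin a new unit to $D$ and extend both maps unitally; their distance is now at most $2\gamma$. By \cite[Theorem~3.1]{Ha} the enlarged algebra has an approximate diagonal consisting of convex combinations $\sum\lambda_ix_i^*\otimes x_i$ with $\norm{x_i}\le1$. The corresponding elements $\sum\lambda_i\tau_2(x_i^*)\tau_1(x_i)$ give a sequence $y_n$ with $\limsup\norm{y_n-1}\le2\gamma$ and $\tau_2(a)y_n-y_n\tau_1(a)\to0$ for all $a$. By weak compactness, or by countable degree-one saturation of coronas (\cite{FH}), there is $y\in Q$ with $\norm{y-1}\le2\gamma$ and $\tau_2(a)y=y\tau_1(a)$ for all $a$. Take $w=y|y|^{-1}$.
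\end{proof}

\section{Approximate maps}\label{sec:apmaps}

All our counterexamples come from sequences of automorphisms which almost converge.

\begin{definition}
Let $\delta>0$. A sequence $\alpha=(\alpha_n)$ in $\Aut(A)$ is \emph{$\delta$-Cauchy} if for all $a\in A$
\[
\limsup_{m,n\to\infty}\norm{\alpha_m(a)-\alpha_n(a)}\le\delta\norm{a},\qquad
\limsup_{m,n\to\infty}\norm{\alpha_m^{-1}(a)-\alpha_n^{-1}(a)}\le\delta\norm{a}.
\]
We also write $\alpha$ for the induced embedding $A\to A_\infty$.
\end{definition}

\begin{lemma}\label{lem:cauchy}
If $\alpha$ is $\delta$-Cauchy, then $d(\alpha(A),A)\le2\delta$ in $A_\infty$, and there is a norm-preserving $9\delta$-automorphism $\varphi$ of $A$ with $\norm{\varphi-\alpha}\le2\delta$.
\end{lemma}

\begin{proof}
For each $a$, let $\varphi(a)=\alpha_n(a)$, where $n=n(a)$ is so large that $\norm{\varphi(a)-\alpha(a)}\le2\delta\norm{a}$. If $b$ is a contraction and $n$ is large, then $a=\alpha_n^{-1}(b)$ satisfies $\norm{\alpha(a)-b}\le2\delta$, and so $\norm{\varphi(a)-b}\le4\delta$. Comparison with the homomorphism $\alpha$ bounds the three algebraic defects of $\varphi$ by $8\delta$, $4\delta$ and $6\delta$.
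\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose that for every $\delta>0$ there are $A\in\cC$ and a $\delta$-Cauchy sequence $\alpha$ in $\Aut(A)$ with $\norm{\alpha-\theta}\ge1/2$ for all $\theta\in\Aut(A)$. Then $\cC$ is neither Ulam stable nor strongly Kadison--Kastler stable.
\end{corollary}

\begin{proof}
The first assertion is immediate from Lemma~\ref{lem:cauchy}. For the second, represent $\Cstar(A,\alpha(A))$ faithfully. If $u\alpha(A)u^*=A$, then $\Ad u\circ\alpha$ is an automorphism of $A$ within $2\norm{u-1}$ of $\alpha$. So $\norm{u-1}\ge1/4$.
\end{proof}

\section{An instability theorem I: Statements}\label{sec:statements}

The following is the quantitative form of Theorem~\ref{thmi:main}.

\begin{theorem}\label{thm:instability}
For every $\delta\in(0,1/2)$ there is $N$ with the following property. If $A$ is separable and has Fell height greater than $2N$, then there is a $3\delta$-Cauchy sequence $\alpha$ of inner automorphisms of $A$ such that $\norm{\alpha-T}\ge1-\delta$ for every linear map $T\colon A\to A$.
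\end{theorem}

For orientation, think of a chain of sites, each of which is empty or carries a spin $\pm1$. Some sites store a spin, and the others read. An occupied reading site rotates the last stored spin by $\delta$ or $-\delta$, according to its own spin, and then erases the memory. At most one interaction crosses any cut of the chain, which gives the Cauchy property. On the other hand, $T$ sends an observable to an element which hardly sees distant sites. So the direction of the rotation can be chosen after $T$ has been evaluated. The following random walk turns many such small advantages into a large one.

\begin{notation}\label{notation}
Fix $\delta\in(0,1/2)$ and let $\beta=\sin2\delta$. For $\kappa\in(0,1/2]$, define an operator $P$ on the real continuous functions on $[-1,1]$ by
\[
(Pf)(t)=\frac{1+\beta}2f\bigl(t+\kappa(1-t^2)\bigr)+\frac{1-\beta}2f\bigl(t-\kappa(1-t^2)\bigr).
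\]
This makes sense because $\kappa(1-t^2)\le1-|t|$.
\end{notation}

\begin{lemma}\label{lem:walk}
There are $\kappa\in(0,1/2]$ and $N$, depending only on $\delta$, such that $(P^N\id)(0)>1-\delta$.
\end{lemma}

\begin{lemma}\label{lem:construction}
In the setting of Notation~\ref{notation}, let $A$ be separable and of Fell height greater than $2N$. There are a $3\delta$-Cauchy sequence $\alpha$ of inner automorphisms of $A$, and nonempty sets $\cS_0,\dots,\cS_N$ of pairs of states of $\tilde A$, with these properties.
\begin{enumerate}
\item\label{con1} If $(\omega,\nu)\in\cS_k$, then $\omega\circ\alpha_n\to\nu$ in the weak$^*$ topology.
\item\label{con2} Let $(\omega,\nu)\in\cS_k$ with $k\ge1$, let $T\colon A\to A$ be linear, let $c\in A$ be a self-adjoint contraction, let $f\in C[-1,1]$ be real and let $\eta>0$. There are $(\omega',\nu')\in\cS_{k-1}$ and a self-adjoint contraction $c'\in A$ such that
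\[
\re\omega'(Tc')<\re\omega(Tc)+\eta\quad\text{and}\quad \nu'(f(c'))>\nu((Pf)(c))-\eta.
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved in \S\ref{sec:proofs}. We first deduce the theorems from them.

\begin{proof}[Proof of Theorem~\ref{thm:instability}]
Take $\kappa$ and $N$ from Lemma~\ref{lem:walk}, and $\alpha$ and $\cS_k$ from Lemma~\ref{lem:construction}. Fix $T$ and $\eta>0$. Start with any pair in $\cS_N$ and with $c=0$, and apply \eqref{con2} successively with $f=P^{N-1}\id,\dots,P\id,\id$. We obtain $(\omega,\nu)\in\cS_0$ and a self-adjoint contraction $c$ with
\[
\re\omega(Tc)<N\eta\quad\text{and}\quad\nu(c)>1-\delta-N\eta.
\]
By \eqref{con1}, $\norm{\alpha(c)-Tc}\ge\nu(c)-\re\omega(Tc)>1-\delta-2N\eta$. Since $\eta$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
The Fell height of $A$ is infinite, so Theorem~\ref{thm:instability} applies for every $\delta$. For small $\delta$, Lemma~\ref{lem:cauchy} gives (1). For (2), take $A_1=\alpha(A)$ and $A_2=A$ in a faithful separable representation of the algebra they generate, and note that $\norm{T-\id_{A_1}}=\norm{T\circ\alpha-\alpha}$. The last assertion follows from Corollary~\ref{cor:criterion}.
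\end{proof}

\section{An instability theorem II: Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Let $(X_n)$ be the Markov chain with transition operator $P$ and $X_0=0$, so that $\mathbb EX_n=(P^n\id)(0)$. We have $\mathbb EX_{n+1}-\mathbb EX_n=\kappa\beta\,\mathbb E(1-X_n^2)$. Since the chain is bounded, $\mathbb E(1-X_n^2)\to0$.

Put $\lambda=\beta/\kappa$. With $s=\beta(1-X_n^2)\in[0,\beta]$,
\[
\mathbb E(e^{-\lambda X_{n+1}}\mid X_n)=e^{-\lambda X_n}(\cosh s-\beta\sinh s)\le e^{-\lambda X_n},
\]
because $\cosh s-1=\tanh(s/2)\sinh s\le\beta\sinh s$. Hence $\mathbb Ee^{-\lambda X_n}\le1$ and $\mathbb P(X_n\le-1/2)\le e^{-\lambda/2}$. On $[-1/2,1]$ we have $1-t\le2(1-t^2)$. Therefore
\[
\limsup_n\mathbb E(1-X_n)\le2e^{-\beta/(2\kappa)},
\]
which is less than $\delta$ if $\kappa$ is small.
\end{proof}

For the rest of this section $A$ is separable. Choose one irreducible representation $\pi$ from each equivalence class, and let $\tilde A$ act on $\cH=\bigoplus_\pi H_\pi$. Let $Z_k$ be the set of those $\pi$ which vanish on $\Fell_k(A)$. If $V$ is an operator defined on $\CC^2\otimes H_\pi$, we write $V^+$ and $V^-$ for its restrictions to the two copies of $H_\pi$.

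\begin{lemma}\label{lem:split}
Let $\pi\in Z_{k+1}$ and let $\xi\in H_\pi$ be a unit vector. There are $\pi_j\in Z_k$, finite-dimensional subspaces $\xi\in L_1\subseteq L_2\subseteq\cdots$ with dense union in $H_\pi$, and partial isometries $V_j\colon\CC^2\otimes H_\pi\to H_{\pi_j}\subseteq\cH$ with initial spaces $\CC^2\otimes L_j$, such that $V_j\to0$ weakly and
\begin{equation}\label{eq:intertwine}
aV_j-V_j(1\otimes a)\to0\quad\text{strongly, for all }a\in\tilde A.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=A/\Fell_k(A)$, and let $\omega$ be the pure state given by $\xi$. By excision (\cite[Proposition~2.2]{AAP}) there are positive contractions $b_j\in B$ with $\omega(b_j)=1$ and
\[
\norm{b_jbb_j-\omega(b)b_j^2}\to0\qquad(b\in B).
\]
Let $c_j=(b_j-1+1/j)_+$. Then $\pi(c_j)\neq0$, whereas $\pi$ annihilates the abelian elements of $B$. So $c_j$ has rank at least two in some $\pi_j\in Z_k$.

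If $\pi(B)$ contains no nonzero compact operator, we may take $\pi_j=\pi$, where $c_j$ has infinite rank. Otherwise $\pi(B)$ contains the projection $p$ onto $\CC\xi$, and excision gives $\norm{p-\pi(b_j)^2}\to0$. Then $\pi(c_j)$ has rank one for large $j$, so $\pi_j\neq\pi$. In both cases, for large $j$ the closed range of $\pi_j(c_j)$ contains orthonormal vectors $\xi_j^+,\xi_j^-$ orthogonal to $\xi$. As $\norm{b_j\xi_j^\pm-\xi_j^\pm}\le1/j$, excision yields
\begin{equation}\label{eq:gram}
\ip{a\xi_j^\pm}{\xi_j^\pm}\to\omega(a),\qquad\ip{a\xi_j^+}{\xi_j^-}\to0\qquad(a\in\tilde A).
\end{equation}

By Kadison's transitivity theorem there are $a_1=1,a_2,\ldots\in\tilde A$ such that the $a_i\xi$ form a finite or countable orthonormal basis of $H_\pi$. By \eqref{eq:gram}, any fixed finite number of the vectors $a_i\xi_j^\pm$ are asymptotically orthonormal. Let $L_j$ be spanned by an initial segment of the basis which grows slowly enough with $j$. After discarding finitely many $j$, orthonormalization gives partial isometries $V_j$ with $V_j^\pm a_i\xi-a_i\xi_j^\pm\to0$ for each $i$. Since $\norm{a\xi_j^\pm}\to\norm{a\xi}$ for all $a$, it follows by density that $V_j^\pm a\xi-a\xi_j^\pm\to0$ for all $a\in\tilde A$. This gives \eqref{eq:intertwine}.

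Finally, a weak cluster point of $(V_j^\pm)$ is an intertwiner $H_\pi\to\cH$, and so is a multiple of the inclusion. The multiple is $\lim_j\ip{\xi_j^\pm}{\xi}=0$.
\end{proof}

Next we distinguish the two copies of $\xi$ by a central sequence.

\begin{lemma}\label{lem:central}
In the situation of Lemma~\ref{lem:split}, let $X\subseteq\cH$ be finite. There are $j(1)<j(2)<\cdots$ and self-adjoint contractions $h_i\in A$ such that
\[
[h_i,a]\to0\ \ (a\in A),\qquad h_i\zeta\to0\ \ (\zeta\in X),\qquad(h_i\mp1)V_{j(i)}^\pm\xi\to0.
\]
\end{lemma}

\begin{proof}
Fix a finite $G\subseteq A$ and $\eta>0$. It suffices to find, for all large $j$, a self-adjoint contraction $h\in A$ with
\begin{equation}\label{eq:central}
\max_{a\in G}\norm{[h,a]}<\eta,\qquad\max_{\zeta\in X}\norm{h\zeta}<\eta,\qquad\norm{(h\mp1)V_j^\pm\xi}<\eta.
\end{equation}
A quasicentral approximate unit (\cite{Arv}) provides a finite rank positive contraction $q$ on $H_\pi$ with $\norm{q\xi-\xi}<\eta$ and $\norm{[q,\pi(a)]}<\eta$ for $a\in G$. Put
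\[
D_j=V_j(\diag(1,-1)\otimes q)V_j^*\in\cB(H_{\pi_j}).
\]
Since $q$ has finite rank, \eqref{eq:intertwine} gives $\limsup_j\norm{[D_j,a]}\le\norm{[q,\pi(a)]}$, and the weak convergence of $V_j$ to $0$ gives $D_j\zeta\to0$. Also $D_jV_j^\pm\xi=\pm V_j^\pm q\xi$. So $D_j$ satisfies \eqref{eq:central} for large $j$.

Fix such a $j$, and view $\cB(H_{\pi_j})$ as a direct summand of $A^{**}$. Let $C$ be the convex set of self-adjoint contractions in $A$ satisfying the last two conditions of \eqref{eq:central}. By Kaplansky's theorem, $D_j$ is in the weak$^*$ closure of $C$. Suppose that the convex set $\{([h,a])_{a\in G}\mid h\in C\}$ missed the open $\eta$-ball of $A^G$, with the maximum norm. Then a functional of norm one would have real part at least $\eta$ on this set, and hence at $([D_j,a])_{a\in G}$. This is impossible, so some $h\in C$ satisfies \eqref{eq:central}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:construction}]
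A \emph{node} is a pair $(\xi,k)$, where $\xi$ is a unit vector in $H_\pi$ for some $\pi\in Z_k$. By the hypothesis on the Fell height there is a node $(\xi_0,2N)$. We construct increasing finite sets of nodes $\cN_n$, unitaries $u_n\in\tilde A$ and self-adjoint contractions $r_n\in A$, starting from
\[
\cN_0=\{(\xi_0,2N)\},\qquad u_0=1,\qquad r_0=0.
\]
The element $r_n$ plays the role of the stored spin. Let $(d_i)$ be dense in the unit ball of $A$ and, once $u_n$ is defined, put $G_n=\{d_i,\ u_n^*d_iu_n\mid i\le n\}$.

Whenever a node $(\xi,k)$ with $k\ge1$ appears, we fix for it a sequence $(V_j)$ as in Lemma~\ref{lem:split}. Each stage $n\ge1$ is assigned to such a node in $\cN_{n-1}$. By bookkeeping we arrange that each of them is assigned infinitely many stages.

Suppose that stage $n$ is assigned to $(\xi,k)$. We will choose $W_n=V_j$, for some $j\ge n$, and a self-adjoint contraction $h\in A$. With $g=(1-|h|)^{1/2}$ we then define
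\begin{align*}
u_n&=u_{n-1},& r_n&=h+gr_{n-1}g&&\text{if $k$ is even},\\
u_n&=u_{n-1}\exp\bigl(\tfrac{i\delta}2(hr_{n-1}+r_{n-1}h)\bigr),& r_n&=gr_{n-1}g&&\text{if $k$ is odd}.
\end{align*}
Since $|h|-1\le gr_{n-1}g\le1-|h|$, the element $r_n$ is a self-adjoint contraction. We obtain $\cN_n$ by adding to $\cN_{n-1}$ the three nodes
\[
(W_n^+\xi,k-1),\qquad(W_n^-\xi,k-1),\qquad\bigl((W_n^+\xi+W_n^-\xi)/\sqrt2,k-1\bigr).
\]
For $s\in[-1,1]$, let $u_n(s),r_n(s)\in\tilde A$ be given by the formulas above with the scalar $s$ in place of $h$. Note that $u_n(0)=u_{n-1}$ and $r_n(0)=r_{n-1}$.

\begin{claim}
The choices can be made so that:
\begin{enumerate}[label=(\alph*)]
\item\label{a} $\norm{[u_m^*u_ne^{i\delta tr_n},a]}<3\delta$ for all $m\le n$, $a\in G_m$ and $t\in[-1,1]$;
\item\label{b} $(u_n-u_{n-1})\zeta$ and $(r_n-r_{n-1})\zeta$ have norm less than $2^{-n}$, for all vectors $\zeta$ occurring in $\cN_{n-1}$;
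\item\label{c} $u_nW_n^\pm\xi-W_n^\pm u_n(\pm1)\xi$ and $r_nW_n^\pm\xi-W_n^\pm r_n(\pm1)\xi$ have norm less than $2^{-n}$.
\end{enumerate}
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:central} to the vectors occurring in $\cN_{n-1}$. We show that $h=h_i$ and $W_n=V_{j(i)}$ work for all large $i$. As $(h_i)$ is central, there is a homomorphism
\[
\Psi\colon C([-1,1],\tilde A)\to\tilde A_\infty
\]
which fixes $\tilde A$ and sends the coordinate function to the class of $(h_i)$. It sends $u_n(\cdot)$ and $r_n(\cdot)$ to the classes of the sequences of candidates for $u_n$ and $r_n$.

Approximate $u_n(\cdot)$ and $r_n(\cdot)$ uniformly by polynomials with coefficients in $\tilde A$. Asymptotically, $h_i$ acts as $0$ on the vectors in \ref{b} and as $\pm1$ on $V_{j(i)}^\pm\xi$. Together with \eqref{eq:intertwine}, this gives \ref{b} and \ref{c} for large $i$.

For $m=n$, condition \ref{a} is automatic, because $\norm{e^{i\delta tr_n}-1}\le\delta$. For $m<n$ and $s,t\in[-1,1]$ we have
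\[
u_m^*u_n(s)e^{i\delta tr_n(s)}=\lambda\,u_m^*u_{n-1}e^{i\delta t'r_{n-1}},
\]
where $\lambda$ is a scalar of modulus one and
\[
t'=t(1-|s|)\ \text{ if $k$ is even},\qquad t'=s+t(1-|s|)\ \text{ if $k$ is odd}.
\]
In both cases $t'\in[-1,1]$. By compactness, the norms in \ref{a} at stage $n-1$ have a maximum $\mu<3\delta$. Applying $\Psi$, we see that for fixed $m<n$, $a$ and $t$, the upper limit as $i\to\infty$ of the norm in \ref{a} is at most $\mu$. These norms are $2\delta$-Lipschitz in $t$, so \ref{a} holds for all large $i$.
\end{proof}

Let $\alpha_n=\Ad u_n^*$. If $i\le m\le n$, then \ref{a} with $t=0$ gives
\[
\norm{u_nd_iu_n^*-u_md_iu_m^*}<3\delta\quad\text{and}\quad\norm{u_n^*d_iu_n-u_m^*d_iu_m}<3\delta.
\]
So $\alpha$ is $3\delta$-Cauchy.

If $\zeta$ occurs in $\cN_n$, then by \ref{b} the limits $U\zeta=\lim_lu_l\zeta$ and $R\zeta=\lim_lr_l\zeta$ exist, and they are within $2^{-n}$ of $u_n\zeta$ and $r_n\zeta$. The vector $U\zeta$ has norm one and lies in the same $H_\pi$ as $\zeta$. Let $n\to\infty$ along the stages assigned to a node $(\xi,k)$. By \ref{c},
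\begin{align}
&UW_n^\pm\xi-W_n^\pm U\xi\to0,\quad RW_n^\pm\xi\mp W_n^\pm\xi\to0&&\text{if $k$ is even},\label{eq:store}\\
&UW_n^\pm\xi-W_n^\pm u_{n-1}e^{\pm i\delta r_{n-1}}\xi\to0&&\text{if $k$ is odd}.\label{eq:read}
\end{align}
Write $\omega_\zeta(a)=\ip{a\zeta}{\zeta}$, and define
\[
\cS_k=\Bigl\{(\omega_\xi,\omega_{U\xi})\Bigm|(\xi,2k)\in\bigcup_n\cN_n\Bigr\}.
\]
These sets are nonempty and satisfy \eqref{con1}.

To prove \eqref{con2}, fix a constructed node $(\xi,2k)$ with $k\ge1$, together with $T$, $c$, $f$ and $\eta$. Let $n$ range over the stages assigned to this node, and put $\xi_n=(W_n^+\xi+W_n^-\xi)/\sqrt2$. By \eqref{eq:intertwine},
\begin{equation}\label{eq:Tconv}
\omega_{\xi_n}(Tc)\to\omega_\xi(Tc).
\end{equation}
For a sign $\tau=\pm1$ let
\[
Y=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad v_\tau=\frac1{\sqrt2}\begin{pmatrix}e^{i\tau\delta}\\e^{-i\tau\delta}\end{pmatrix},\qquad\zeta_n^\tau=W_n(v_\tau\otimes U\xi).
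\]
The matrix $\tau Y$ has eigenvalues $\pm1$, and $\ip{\tau Yv_\tau}{v_\tau}=\beta$.

The range of $W_n$ is a finite-dimensional subspace of an irreducible representation. So Kadison's transitivity theorem gives a self-adjoint contraction $y_n\in A$ with $y_nW_n=W_n(Y\otimes1)$. Put
\[
b_n=\kappa(1-c^2)^{1/2}y_n(1-c^2)^{1/2}.
\]
Both $c+b_n$ and $c-b_n$ are self-adjoint contractions in $A$. By \eqref{eq:intertwine},
\[
(c+\tau b_n)W_n-W_n\bigl(1\otimes c+\kappa\tau Y\otimes(1-c^2)\bigr)\to0\quad\text{strongly}.
\]
This relation passes to polynomials in the two self-adjoint operators, and hence to $f$. Since $W_n^*W_n\to1$ strongly, diagonalizing $\tau Y$ shows that, for both signs,
\begin{equation}\label{eq:Pconv}
\omega_{\zeta_n^\tau}(f(c+\tau b_n))\to\omega_{U\xi}((Pf)(c)).
\end{equation}
For self-adjoint $r$ we have $\norm{e^{i\tau\delta r}\zeta-e^{\pm i\tau\delta}\zeta}\le\delta\norm{r\zeta\mp\zeta}$. Applying this to $\zeta=W_n^\pm\xi$ and using \eqref{eq:store}, we get
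\begin{equation}\label{eq:gamma}
\gamma_n:=\max_\tau\,\limsup_{l\to\infty}\norm{u_le^{i\tau\delta r_l}\xi_n-\zeta_n^\tau}\to0.
\end{equation}

Fix $n$ so large that the errors in \eqref{eq:Tconv} and \eqref{eq:Pconv}, and the number $2\norm{f}_\infty\gamma_n$, are less than $\eta/3$. Now choose $\tau$ with $\tau\re\omega_{\xi_n}(Tb_n)\le0$, and let $c'=c+\tau b_n$. Since $T$ is linear,
\[
\re\omega_{\xi_n}(Tc')<\re\omega_\xi(Tc)+\eta/3.
\]
Let $l$ range over the stages assigned to $(\xi_n,2k-1)$, and put $\xi_l'=W_l^\tau\xi_n$. Then $(\xi_l',2k-2)\in\cN_l$. By \eqref{eq:intertwine},
\[
\omega_{\xi_l'}(Tc')\to\omega_{\xi_n}(Tc')\quad\text{and}\quad\omega_{W_l^\tau\zeta_n^\tau}(f(c'))\to\omega_{\zeta_n^\tau}(f(c')).
\]
By \eqref{eq:read} and \eqref{eq:gamma}, $\limsup_l\norm{U\xi_l'-W_l^\tau\zeta_n^\tau}\le\gamma_n$. So $c'$ and $(\omega',\nu')=(\omega_{\xi_l'},\omega_{U\xi_l'})$ satisfy \eqref{con2} for all large $l$.
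\end{proof}

\section{A stability theorem}\label{sec:stability}

In this section $O(\gamma)$ denotes a quantity bounded by a constant multiple of $\gamma$ once $\gamma>0$ is small enough. The constant and the threshold depend only on $n$.

\begin{theorem}\label{thm:stability}
Fix $n$. Let $A$ be separable with $\hgt(A)\le n$, and let $B$ be any $\Cstar$-algebra.
\begin{enumerate}
\item\label{st1} If $A,B\subseteq\cB(H)$ and $d(A,B)<\gamma$, with $\gamma$ small enough, then $uAu^*=B$ for a unitary $u$ with $\norm{u-1}=O(\gamma)$.
\item\label{st2} For every $\e>0$ there is $\delta>0$, depending only on $\e$ and $n$, such that every $\delta$-isomorphism $A\to B$ is within $\e$ of an isomorphism.
\end{enumerate}
\end{theorem}

We say that $\Cstar$-subalgebras $A,B$ of a von Neumann algebra $M$ form a \emph{$\gamma$-pair} if $d(A,B)\le\gamma$ and both inclusions identify $M$ with the bidual. If $A$ is separable and $\gamma<1/2$, then $B$ is separable, by Riesz's lemma.

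\begin{lemma}\label{lem:ideals}
Let $(A,B)$ be a $\gamma$-pair in $M$, where $\gamma<1/3$. Let $I$ be an ideal of $A$ with support projection $z\in M$, and let $J=B\cap zM$. Then $(I,J)$ is a $3\gamma$-pair in $zM$, and $(A/I,B/J)=(A(1-z),B(1-z))$ is a $\gamma$-pair in $(1-z)M$.
\end{lemma}

\begin{proof}
We have $I=A\cap zM$. If $a\in I$ and $b\in B$ are contractions, the distance from $b$ to $J$ is $\norm{b(1-z)}\le\norm{a-b}$. So $a$ is at distance at most $3\norm{a-b}$ from the unit ball of $J$. By symmetry, $d(I,J)\le3\gamma$. The weak$^*$ closure of $J$ is contained in $zM$ and is at distance less than $1$ from it, so it equals $zM$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:blocks}
If $(A,B)$ is a $\gamma$-pair, $\gamma$ is small and $A$ is a separable block, then there is an isomorphism $\theta\colon A\to B$ with $\norm{\theta-\id_A}=O(\gamma)$. The constants are absolute.
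\end{lemma}

\begin{proof}
Suppose that $A=\cK(H)$, so that $M=\cB(H)$. Every contraction in $B$ has essential norm at most $\gamma$. Hence $B\subseteq\cK(H)$, and so $B=A$.

Suppose now that $A$ is $d$-homogeneous. The irreducible representations of both algebras correspond to the type I factor summands $z_xM$ of $M$, so $B$ is $d$-homogeneous too. By Lemma~\ref{lem:ideals}, applied in both directions, the two spectra are the same topological space $X$. Thus $A$ and $B$ are the algebras of sections vanishing at infinity of two locally trivial $M_d$-bundles over $X$ (\cite{Fe}), which have the same fibres $z_xM$.

Fix $x_0\in X$. Near $x_0$ choose trivializations $\rho_x,\sigma_x\colon M_d\to z_xM$ of the two bundles, with $\rho_{x_0}=\sigma_{x_0}$. Given a contraction $m\in M_d$, take a contraction in $A$ equal to $\rho_x(m)$ near $x_0$, and approximate it by an element of $B$. Continuity of the latter section shows that
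\[
\limsup_{x\to x_0}\norm{\rho_x(m)-\sigma_x(m)}\le2\gamma.
\]
The unit ball of $M_d$ is compact, so $\norm{\rho_x-\sigma_x}\le3\gamma$ near $x_0$. Using the maps $\sigma_x\rho_x^{-1}$, we obtain an open cover $(O_i)$ of $X$ and isomorphisms $(\theta^i_x)_{x\in O_i}$ between the restricted bundles, with $\norm{\theta_x^i-\id}\le3\gamma$.

Call a unitary matrix \emph{normalized} if it equals $e^{ih}$ with $h=h^*$, $\norm{h}<1$ and $\tr h=0$. If $\norm{\Ad u-\id}\le\eta$, any two eigenvalues of $u$ are within $\eta$ of each other. So an automorphism of $M_d$ within $O(\gamma)$ of the identity has a unique normalized implementing unitary. This unitary is within $O(\gamma)$ of $1$ and depends continuously on the automorphism. If $e^{ih}$ and $e^{ih'}$ are normalized and close to $1$, then $e^{-ih}e^{ih'}$ is normalized. Indeed, $\tr\log(e^{-ish}e^{ish'})$ is continuous in $s\in[0,1]$ and has values in $2\pi i\mathbb Z$.

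Let $u_x^i$ be the normalized unitary implementing $\theta_x^i$. Then $(u_x^j)^*u_x^i$ is the normalized unitary implementing $(\theta_x^j)^{-1}\theta_x^i$, so it is a continuous section of the bundle of $A$ over $O_i\cap O_j$. Take a locally finite partition of unity $(f_i)$ subordinate to $(O_i)$, and let $w_x$ be the unitary part of $\sum_if_i(x)u_x^i$. Then $\norm{w_x-1}=O(\gamma)$. On $O_j$, the section $(u_x^j)^*w_x$ is the unitary part of $\sum_if_i(x)(u_x^j)^*u_x^i$, and so it is continuous for the bundle of $A$. Therefore $(\Ad w_x)$ is an isomorphism of the two bundles. Let $\theta\colon A\to B$ be the induced isomorphism.

The norm of $B$ is computed in the fibres. So for $a\in A$ and $b\in B$,
\[
\norm{\theta(a)-a}\le\norm{\theta(a)-b}+\norm{a-b}\le\sup_x\norm{(\theta(a)-a)z_x}+2\norm{a-b}.
\]
Hence $\norm{\theta-\id_A}=O(\gamma)$.
\end{proof}

\begin{proposition}\label{prop:pairs}
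If $(A,B)$ is a $\gamma$-pair, $\gamma$ is small, $A$ is separable and $\hgt(A)\le n$, then there is an isomorphism $\Theta\colon A\to B$ with $\norm{\Theta-\id_A}=O(\gamma)$.
\end{proposition}

\begin{proof}
Suppose first that $A$ is a direct sum of blocks. The corresponding ideals of $B$ are orthogonal and their supports add up to $1$, so $B$ is their direct sum. Lemmas~\ref{lem:ideals} and~\ref{lem:blocks} then settle the case $n=1$.

For the inductive step let $I=\Bl(A)$, and let $z$ and $J$ be as in Lemma~\ref{lem:ideals}. There are isomorphisms $\theta\colon I\to J$ and $\sigma\colon A(1-z)\to B(1-z)$ within $O(\gamma)$ of the inclusions. The normal extension $\bar\theta$ of $\theta$ is an automorphism of $zM$ within $O(\gamma)$ of the identity, and it maps $\cM(I)$ onto $\cM(J)$. For $a\in A$ choose $b_a\in B$ with $b_a(1-z)=\sigma(a(1-z))$. The formulas
\[
\tau_1(a+I)=\bar\theta(az)+J,\qquad\tau_2(a+I)=b_az+J
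\]
define homomorphisms $A/I\to\cM(J)/J$, which do not depend on the choice of $b_a$.

Let $a$ be a contraction, and take $b\in B$ with $\norm{a-b}=O(\gamma)$. Then $\norm{\sigma(a(1-z))-b(1-z)}=O(\gamma)$, so $b_a$ can be chosen within $O(\gamma)$ of $b$. Hence $\norm{\tau_1-\tau_2}=O(\gamma)$. By Lemma~\ref{lem:intertwine}, $\tau_2=\Ad w\circ\tau_1$ with $\norm{w-1}=O(\gamma)$. Lift $w$ to a unitary $v\in\cM(J)$ with $\norm{v-z}=O(\gamma)$, and define
\[
\Theta(a)=v\bar\theta(az)v^*+\sigma(a(1-z)).
\]
Then $\Theta(a)-b_a\in J$, so $\Theta$ is a homomorphism into $B$. It is within $O(\gamma)$ of the inclusion. It is therefore injective, and it is surjective by Riesz's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
\eqref{st1}: In the universal representation of $\Cstar(A,B)$, the weak closures of $A$ and $B$ are their biduals, and $A^{**}$ is injective. By Theorem~\ref{thm:christensen} there is a unitary $v$ with $\norm{v-1}=O(\gamma)$ such that $(A,vBv^*)$ is an $O(\gamma)$-pair. Proposition~\ref{prop:pairs} now gives an isomorphism $A\to B$ within $O(\gamma)$ of the inclusion. Apply Lemma~\ref{lem:intertwine} to these two maps, in the original $\cB(H)$.

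\eqref{st2}: Represent $B$ faithfully on $H$ and fix a small $\gamma$. If $\delta<\gamma$ is small enough, Theorem~\ref{thm:roydor} gives a homomorphism $\rho\colon A\to\cB(H)$ within $\gamma$ of a given $\delta$-isomorphism $\varphi$. Then $\rho$ is injective and $d(\rho(A),B)<2\gamma$. With $u$ as in \eqref{st1}, the map $\Ad u\circ\rho$ is an isomorphism $A\to B$ within $O(\gamma)$ of $\varphi$.
\end{proof}

\section{Consequences: Ulam stable classes}\label{sec:classes}

Johnson's algebra $C([0,1],\cK)$ has Fell height one, so Theorem~\ref{thm:instability} does not account for it. We need a second obstruction. Let $\TT_r$ be the tree of sequences of natural numbers of length at most $r$. We write $|t|$ for the length of $t$, and $s<t$ if $s$ is a proper initial segment of $t$.

\begin{definition}
An \emph{escaping tree} of depth $r$ in $A$ is a family $(x_t)_{t\in\TT_r}$ of elements of norm one such that:
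\begin{enumerate}[label=(\roman*)]
\item\label{e1} $x_s^*x_t=0$ for $s\neq t$;
\item\label{e2} $|x_s||x_t|=|x_t|$ if $s<t$, and $|x_s||x_t|=0$ if $s$ and $t$ are incomparable;
\item\label{e3} if $p_t\in A^{**}$ is the range projection of $x_t$ and $q_S=\sum_{t\notin S}p_t$, then $\norm{aq_S}\to0$ for each $a\in A$, as the finite set $S$ increases to $\TT_r$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:escape}
For every $\delta>0$ there is $r$ such that, if $A$ contains an escaping tree of depth $r$, then there is a $\delta$-Cauchy sequence $\alpha$ of inner automorphisms of $A$ with $\norm{\alpha-\theta}\ge1$ for all $\theta\in\Aut(A)$.
\end{proposition}

\begin{proof}
Let $M=(M_{kl})_{0\le k,l\le r}$ have entries $\lambda_r/|k-l|$ when $k-l$ is odd and $0$ otherwise, where $\lambda_r>0$ is chosen so that $\norm{M}=1$. Testing on a constant vector shows that $\lambda_r\to0$. Let $E_l$ be the projection onto the coordinates $0,\dots,l$. Hilbert's inequality gives $\norm{(1-E_l)ME_l}\le\pi\lambda_r$. Also, $M$ anticommutes with $\Lambda=\diag((-1)^l)$.

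For a finite $S\subseteq\TT_r$ closed under initial segments, put
\[
h_S=\sum_{s<t,\ t\in S}M_{|s||t|}(x_sx_t^*+x_tx_s^*),\qquad u_S=\exp(i\pi h_S/4).
\]
Then $h_Sq_S=0$, and for $S\subseteq S'$,
\begin{equation}\label{eq:corner}
(h_{S'}-h_S)(1-q_S)=\sum_{s<t,\ s\in S,\ t\in S'\setminus S}M_{|t||s|}\,v_t|x_t|v_s^*,
\end{equation}
where $x_t=v_t|x_t|$ is the polar decomposition. The row $(v_t)_{t\in S'}$ is a contraction by \ref{e1}. So the norm of \eqref{eq:corner} is at most that of the corresponding matrix $(M_{|t||s|}|x_t|)_{t,s}$ over the commutative algebra generated by the $|x_t|$. By \ref{e2}, a character of this algebra is nonzero on $|x_t|$ only for $t$ in an initial segment of one branch. It therefore sends that matrix to a copy of $D(1-E_l)ME_l$, for some $l$ and some diagonal contraction $D$, or to $0$. Thus \eqref{eq:corner} has norm at most $\pi\lambda_r$.

By Duhamel's formula, $\norm{(u_{S'}-u_S)(1-q_S)}\le\pi\lambda_r$, and the same holds for $u_{S'}^*$ and $u_S^*$. Take an increasing sequence of such sets $S_n$ with union $\TT_r$. By \ref{e3}, $\alpha_n=\Ad u_{S_n}$ defines a $2\pi\lambda_r$-Cauchy sequence. It is $\delta$-Cauchy if $r$ is large.

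Fix $\theta\in\Aut(A)$ and $\eta>0$, and let $f_t=x_tx_t^*$. By \ref{e3}, $\norm{af_t}\to0$ as $t$ leaves finite sets. Note that $\norm{\theta(f_t)f_s}=\norm{f_t\theta^{-1}(f_s)}$. So we can recursively choose a branch $t_0<\dots<t_r$ with
\begin{equation}\label{eq:branch}
\norm{\theta(f_{t_k})f_{t_l}}<\eta\qquad(k\neq l).
\end{equation}
In some representation of $A$ there is a unit vector $\xi$ fixed by $|x_{t_r}|$. Then $|x_t|\xi=\xi$ on the branch, and $|x_t|\xi=0$ off it. So $Le_l=x_{t_l}\xi$ defines an isometry $L$ on $\CC^{r+1}$, and $h_SL=LM$ whenever $S$ contains the branch. The contraction $f=\sum_l(-1)^lf_{t_l}$ satisfies $fL=L\Lambda$. Hence, for large $n$,
\[
L^*\alpha_n(f)L=e^{i\pi M/4}\Lambda e^{-i\pi M/4}=\cos(\pi M/2)\Lambda+i\sin(\pi M/2)\Lambda.
\]
The contractive map $Z\mapsto(Z-\Lambda Z\Lambda)/2$ annihilates diagonal matrices, and sends this matrix to $i\sin(\pi M/2)\Lambda$, which has norm one. So $L^*\alpha_n(f)L$ is at distance at least $1$ from the diagonal matrices.

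On the other hand $f_{t_l}Le_l=Le_l$, so by \eqref{eq:branch} every off-diagonal entry of $L^*\theta(f)L$ has modulus at most $(r+1)\eta$. Thus $\norm{\alpha(f)-\theta(f)}\ge1-(r+1)^2\eta$, and $\eta$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:cttree}
Let $I$ be separable and generated as an ideal by one abelian element. If $\hgt(I)>r$, then $I$ contains an escaping tree of depth $r$. If $I$ is an ideal of an algebra $A$ with Hausdorff spectrum, the tree can be chosen to be escaping in $A$.
\end{lemma}

\begin{proof}
If $c$ is the abelian element, then $\overline{cIc}=C_0(X)$, where $X$ is the spectrum of $I$, and $I$ is the algebra of compact operators on the Hilbert $C_0(X)$-module $E=\overline{Ic}$. We view $E$ as the space of sections of a continuous field of Hilbert spaces $(H_y)_{y\in X}$. Let $X_k\subseteq X$ be the spectrum of $I/\Bl_k(I)$. Then $X_r\neq\emptyset$.

\begin{claim}\label{claim:escape}
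If $y\in X_{k+1}$, there are distinct $y_n\in X_k\setminus\{y\}$ converging to $y$, and unit vectors $\eta_n\in H_{y_n}$, such that $\ip{\zeta(y_n)}{\eta_n}\to0$ for all $\zeta\in E$.
\end{claim}

\begin{proof}
The function $\dim H_y$ is lower semicontinuous. Suppose that it is finite at $y$. It is not constant on any neighbourhood of $y$ in $X_k$, so we can choose $y_n$ with $\dim H_{y_n}>\dim H_y$. Fix sections whose values at $y$ form a basis, and take $\eta_n$ orthogonal to their values at $y_n$. This suffices, since every section differs from a linear combination of these by one that vanishes at $y$.

Suppose that $H_y$ is infinite-dimensional. The point $y$ is not isolated in $X_k$, and $\dim H_{y_n}\to\infty$ along any sequence converging to $y$. Take $\eta_n$ orthogonal to the values at $y_n$ of longer and longer initial segments of a dense sequence in $E$.
\end{proof}

For such vectors, $\norm{a(y_n)\eta_n}\to0$ for all $a\in I$, since rank one operators span a dense subspace of $I$. Fix a strictly positive $e\in I$ and positive numbers $\e_t$ with $\sum_t\e_t<\infty$. We construct sections $\zeta_t$ of norm one, and open sets $O_t$ meeting $X_{r-|t|}$, such that $\norm{\zeta_t(y)}=1$ on $O_t$. We take $\zeta_\emptyset$ with compact support. For the immediate successors $t$ of a node $s$ we require that
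\begin{itemize}
\item the $\zeta_t$ have pairwise disjoint supports contained in $O_s$,
\item $\zeta_t$ is pointwise orthogonal to $\zeta_{s'}$ for all $s'\le s$, and
\item $\norm{e(y)\zeta_t(y)}\le\e_t\norm{\zeta_t(y)}$ for all $y$.
\end{itemize}
To achieve this, apply Claim~\ref{claim:escape} at a point of $O_s\cap X_{r-|s|}$. The $\zeta_{s'}$, for $s'\le s$, are orthonormal on $O_s$. After passing to a subsequence and making a small perturbation, we may assume that $y_n\in O_s$, that $\eta_n$ is orthogonal to all $\zeta_{s'}(y_n)$, and that $\norm{e(y_n)\eta_n}<\e_{s^\frown n}$. Extend $\eta_n$ to a section and subtract its components along the $\zeta_{s'}$. Then normalize it near $y_n$ and cut it off in a small neighbourhood of $y_n$. This gives $\zeta_{s^\frown n}$.

Let $x_t$ be the rank one operator given by $x_t(y)v=\ip{v}{\zeta_\emptyset(y)}\zeta_t(y)$. The first two requirements give \ref{e1} and \ref{e2}. The third gives $x_t^*e^2x_t\le\e_t^2x_t^*x_t$, so $\norm{ep_t}\le\e_t$. Hence $\norm{eq_S}\to0$, and \ref{e3} follows.

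Finally, suppose that $A$ has Hausdorff spectrum. Take $f\in C_c(X)$ equal to $1$ on the support of $\zeta_\emptyset$. By the Dauns--Hofmann theorem $f$ is a central multiplier of $A$. We have $fa\in I$ and $aq_S=(fa)q_S$ for all $a\in A$, so \ref{e3} holds in $A$.
\end{proof}

\begin{lemma}\label{lem:stabletree}
If $\hgt(A)>r$, then $A\otimes\cK$ contains an escaping tree of depth $r$.
\end{lemma}

\begin{proof}
We show by induction on $k$ that every hereditary subalgebra $D\not\subseteq\Bl_k(A)$ contains positive elements $(c_t)_{t\in\TT_k}$ of norm one satisfying \ref{e2}. By functional calculus there are positive contractions $c_\emptyset,c\in D$ with $c_\emptyset c=c$ and $c\notin\Bl_k(A)$. This settles the case $k=0$.

If $k\ge1$, the image of $\overline{cAc}$ in $A/\Bl_{k-1}(A)$ is infinite-dimensional. Otherwise it would be spanned by minimal projections of the quotient, each of which generates an elementary ideal, and $c$ would belong to $\Bl_k(A)$. So this image contains a self-adjoint element with infinite spectrum. Applying functional calculus to a lift, we find pairwise orthogonal positive elements $a_n\in\overline{cAc}\setminus\Bl_{k-1}(A)$. Use the inductive hypothesis in each $\overline{a_nAa_n}$.

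Now take $D=A$ and $k=r$, and put $x_t=c_t\otimes e_{t,\emptyset}\in A\otimes\cK(\ell_2(\TT_r))$. Conditions \ref{e1} and \ref{e2} are clear, and \ref{e3} holds because $p_t\le1\otimes e_{t,t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:classes}]
By Theorem~\ref{thm:stability}, (3) implies (1) and (2). Assume (1) or (2). By Corollary~\ref{cor:criterion} and Theorem~\ref{thm:instability}, the Fell heights of the members of $\cC$ are bounded by some $k$. By Corollary~\ref{cor:criterion}, Proposition~\ref{prop:escape} and Lemma~\ref{lem:cttree}, there is $r$ such that every member of $\cC$ generated as an ideal by one abelian element has height at most $r$.

If $B\in\cC$, then $\Fell(B)$ is a closed sum of ideals of this kind, so $\hgt(\Fell(B))\le r$. Applying this to the quotients $B=A/\Fell_j(A)$, we get $\hgt(A)\le kr$ for every $A\in\cC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:examples}]
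All the positive assertions follow from Theorem~\ref{thm:stability}; for (3), recall that virtually abelian groups have subhomogeneous $\Cstar$-algebras. We turn to the negative ones.

(1): A simple $\Cstar$-algebra of type I is elementary, so Theorem~\ref{thmi:main} applies.

(2): Suppose that $\hgt(A)=\infty$. If $A\cong A\otimes\cK$, then $A$ contains escaping trees of every depth, by Lemma~\ref{lem:stabletree}. If $A$ has continuous trace, then its spectrum is Hausdorff and $A=\Fell(A)$. The ideals generated by single abelian elements then have unbounded height, and Lemma~\ref{lem:cttree} gives the same conclusion. Apply Proposition~\ref{prop:escape} and Corollary~\ref{cor:criterion}.

(3): If either algebra is of type I, then it is nuclear, the group is amenable and the two algebras coincide. By Thoma's theorem (\cite{Th}) the group is then virtually abelian. Otherwise Theorem~\ref{thmi:main} applies.

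(4): Let $D_r$ be the algebra of all $f\in C([0,1]^r,M_{r+1})$ such that, for $0\le j<r$, $f(y)\in M_{j+1}\oplus0$ whenever $y_{j+1}=\dots=y_r=0$. It is generated as an ideal by the abelian projection $e_{11}$. The spectrum of $D_r/\Bl_k(D_r)$ is $[0,1]^{r-k}\times\{0\}$ for $k\le r$, so $\hgt(D_r)=r+1$.

Given $\delta$, take $r$ and a $\delta$-Cauchy sequence $\alpha$ in $\Aut(D_r)$ from Proposition~\ref{prop:escape} and Lemma~\ref{lem:cttree}. It extends to a $2\delta$-Cauchy sequence in $\Aut(\tilde D_r)$. Suppose that $\theta\in\Aut(\tilde D_r)$ and $\norm{\theta-\alpha}<1$. Distinct characters are at distance $2$, so $\theta$ fixes the character with kernel $D_r$. Then $\theta$ restricts to an automorphism of $D_r$, contradicting the choice of $\alpha$. Now apply Corollary~\ref{cor:criterion}.
\end{proof}

\section{Consequences: Isomorphisms of reduced products}\label{sec:redprod}

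An isomorphism of reduced products is \emph{topologically trivial} if its graph, pulled back to the unit balls of the two products, is Borel in the product topology. It is \emph{algebraically trivial} if it is induced by isomorphisms $A_n\to B_{g(n)}$, where $g$ is a bijection between cofinite subsets of $\NN$.

\begin{proof}[Proof of Theorem~\ref{thmi:corona}]
(1): Let $S$ be the set of $n$ for which $A_n$ is not of type I. For $n\in S$, Theorem~\ref{thm:instability} and Lemma~\ref{lem:cauchy} give embeddings $\alpha^n\colon A_n\to(A_n)_\infty$ and norm-preserving $\e_n$-automorphisms $\varphi_n$ of $A_n$ such that $\e_n\to0$, $\norm{\varphi_n-\alpha^n}\le\e_n$, and $\varphi_n$ is at distance more than $1/2$ from every linear map. For $n\notin S$ let $\varphi_n$ and $\alpha^n$ be the identity. By \cite[Proposition~3.11]{MV}, the $\varphi_n$ induce an automorphism $\Phi$ of $\prod A_n/\bigoplus A_n$. Its graph consists of the pairs $(a,b)$ with $\norm{\alpha^n(a_n)-b_n}\to0$, so it is Borel.

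Suppose that $T\colon\prod A_n\to\prod A_n$ is a bounded linear lift of $\Phi$, and let $T_n\colon A_n\to A_n$ be its compression to the $n$-th coordinate. Choose contractions $a_n\in A_n$ and functionals $f_n$ of norm one such that
\[
|f_n(T_na_n-\varphi_n(a_n))|>1/2\qquad(n\in S).
\]
Let $a=(a_n)$, and for $X\subseteq\NN$ define
\[
\mu_n(X)=f_n\bigl(T(\chi_Xa)_n\bigr)-\chi_X(n)f_n(\varphi_n(a_n)).
\]
These are bounded finitely additive measures. Since $T$ lifts $\Phi$ and $\varphi_n(0)=0$, we have $\mu_n(X)\to0$ for every $X$. Phillips' lemma (\cite[Chapter~VII]{Di}) states that in this situation $\sum_k|\mu_n(\{k\})|\to0$. But $|\mu_n(\{n\})|>1/2$ for all $n\in S$, a contradiction.

(2): Each $A_n$ is nuclear, so it has the metric approximation property. By \cite[Theorem~6.1 and Lemma~3.12]{MV}, every isomorphism of the two reduced products is induced by $\e_n$-isomorphisms $\varphi_n\colon A_n\to B_{g(n)}$, where $\e_n\to0$ and $g$ is a bijection between cofinite sets. By Theorem~\ref{thm:stability}\eqref{st2} there are isomorphisms $\theta_n\colon A_n\to B_{g(n)}$, for all large $n$, with $\norm{\theta_n-\varphi_n}\to0$. They induce the same map.
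\end{proof}

\begin{corollary}
Assume $\OCA+\MA_{\aleph_1}$, and let $A$ be simple, unital and separable. All automorphisms of $\ell_\infty(A)/c_0(A)$ are algebraically trivial if and only if $A$ is a full matrix algebra.\qed
\end{corollary}

\section{Open questions}\label{sec:questions}

For a single separable algebra we have shown that finite height implies Ulam stability, and that Ulam stability implies finite Fell height. Corollary~\ref{cori:examples} closes the gap for several families. In general, however, an escaping tree in an ideal need not be escaping in the whole algebra, and our methods leave the following case open.

\begin{question}\label{q:single}
Which separable $\Cstar$-algebras of finite Fell height and infinite height are Ulam stable?
\end{question}

Our two obstructions are of different kinds. The first excludes all linear approximations, while the proof of Proposition~\ref{prop:escape} uses the fact that $\theta$ is an automorphism.

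\begin{question}
For which separable $A$ are all sufficiently accurate approximate automorphisms uniformly close to linear maps $A\to A$? Does this hold whenever $A$ has a finite composition series with continuous trace quotients?
\end{question}

Separability enters \S\ref{sec:proofs} through the central sequences that drive the construction. Coronas have a weak substitute for them, which suggests our last question.

\begin{question}
Is the Ulam stability of the Calkin algebra independent of $\ZFC$?
\end{question}

\end{document}
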